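\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Var}{Var}
\begin{document}
\title{The KPZ crossover in the limit profile of the weakly asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the total variation limit profile of the exclusion process on a segment of $N$ sites, from the worst initial state, when the bias $b$ satisfies $N^{-1}\log^3N\ll b\lesssim N^{-1/3}$. For $b\ll N^{-1/3}$ the profile is Gaussian at density $1/2$ and Poissonian at the other densities. For $b\asymp N^{-1/3}$ it is an explicit functional of the KPZ equation, which interpolates between these profiles and the Tracy--Widom profile known for fixed bias. The main tool is a martingale identity, which matches a degenerate limit of the fused four point relation of \cite{Lin20} and turns the density of the process with respect to equilibrium into a mixture of exponential martingales.
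\end{abstract}
\maketitle

\section{Introduction}

\subsection{Limit profiles and the KPZ equation}
A sequence of Markov chains has \emph{cutoff} if its total variation distance to equilibrium falls from $1$ to $0$ in a window much shorter than the mixing time. The \emph{limit profile} is the shape of this fall. Our profiles are built from two objects.

The first is the solution of the stochastic heat equation $\partial_T\mathcal Z=\frac12\partial_X^2\mathcal Z+\mathcal Z\dot W$ with $\mathcal Z(0,\cdot)=\delta_0$. Its logarithm is the narrow wedge solution of the KPZ equation. Put $\W_0=1$ and $\W_T=\sqrt{2\pi T}\,\mathcal Z(T,0)$. By Brownian scaling, in law,
\begin{equation}\label{eq:chaos}
\W_T=1+\sum_{j\ge1}T^{j/4}\int_{0<s_1<\dots<s_j<1}\int_{\mathbb R^j}\psi_j(\mathbf s,\mathbf x)\,W(ds_1dx_1)\cdots W(ds_jdx_j),
\end{equation}
where $\psi_j(\mathbf s,\cdot)$ is the joint density of a standard Brownian bridge at times $s_1,\dots,s_j$. One has $\W_T>0$ almost surely \cite{Mue91}. As $T\to\infty$, by \cite{ACQ11},
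\begin{equation}\label{eq:TW}
\PP\big(\log\W_T+T/24\le 2^{-1/3}T^{1/3}u\big)\to F_{\mathrm{GUE}}(u).
\end{equation}

The second is a family of laws $Q_a$, $a\ge0$, which depends on a density $\alpha\in(0,1/2]$.
\begin{itemize}
\item If $\alpha=1/2$, then $Q_a$ is the normal law with mean $a$ and variance $1$.
\item If $\alpha<1/2$, then $Q_a$ is the law of the Poisson process on $(0,\infty)$ with intensity $(1+a\rho_*y^{\rho_*-1})\,dy$, where $\rho_*=\sqrt\alpha/(\sqrt\alpha+\sqrt{1-\alpha})$.
\end{itemize}
For a random variable $a\geq 0$ we define the number
\[
\Psi_\alpha(a)=\|\E Q_a-Q_0\|_{\TV}.
\]
Thus $\Psi_{1/2}(a)=\sup_{r\in\mathbb R}\{\E\Phi(a-r)-\Phi(-r)\}$, where $\Phi$ is the normal distribution function.

For the symmetric exclusion process, Lacoin proved cutoff on the segment \cite{Lac16a} and found a Gaussian profile on the circle \cite{Lac16b}. For a fixed bias $b>0$, the order of the mixing time was found in \cite{BBHM05} and cutoff was proved in \cite{LL19}. Bufetov and Nejjar \cite{BN22} then showed that the window is of order $N^{1/3}$ and that the profile is $1-F_{\mathrm{GUE}}$. See \cite{Zha22,HS23} for the analogues with colors and with an open boundary. For vanishing bias, Levin and Peres \cite{LP16} found the order of the mixing time. Labb\'e and Lacoin \cite{LL20} proved that it is asymptotic to $(\sqrt\alpha+\sqrt{1-\alpha})^2N/b$ when $\log N/N\ll b\ll1$, and they also treated $b\ll\log N/N$. For $\log N/N\ll b\ll 1$, to our knowledge, neither the window nor the profile has been identified.

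This leaves the question of what replaces the Tracy--Widom profile as the bias is turned off, and at which bias the change occurs. We show that it occurs at $b\asymp N^{-1/3}$, and we compute the profile at and below this scale.

\subsection{The exclusion process on a segment}
Fix $p\in(1/2,1)$ and write $b=2p-1$ and $q=p/(1-p)=e^\theta$. A \emph{height function} of $\eta\in\{0,1\}^{\Z}$ is a map $H:\Z\to\Z$ with $H(x)-H(x-1)=\eta_x$.

\begin{defin}
In the asymmetric simple exclusion process (ASEP), each bond $(x,x+1)$ rings at rate one. At a ring, $H(x)$ is replaced by $\max\{H(x-1),H(x+1)-1\}$ with probability $p$, and by $\min\{H(x-1)+1,H(x+1)\}$ otherwise. Thus particles jump right at rate $p$ and left at rate $1-p$.

For the process on a segment with $k$ particles and $n=N-k$ holes, we use the sites $-n+1,\dots,k$, and only the bonds with $-n<x<k$ ring. Sites to the left of the segment are empty, sites to the right are occupied, and $H(x)=\sum_{z\le x}\eta_z$.
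\end{defin}

Both updates are increasing in $H$. So the \emph{basic coupling}, in which all processes use the same rings and choices, preserves the order of height functions. Let $P_t$ and $\pi$ be the semigroup and the stationary law on the segment, and set
\[
d_N(t)=\max_{\eta_0}\|P_t(\eta_0,\cdot)-\pi\|_{\TV}.
\]
The \emph{packed state} has all particles at the left end of the segment.

\subsection{Four point relation}
Borodin and Gorin \cite{BG19} observed that, around a stochastic six vertex, a linear combination of the four values of $q^H$ has conditional mean zero and an explicit conditional variance. Lin \cite[Theorems 2.3 and 2.5]{Lin20} used fusion to extend this to vertices of any spins $I/2,J/2$, and derived Gaussian fluctuations from the martingale central limit theorem. At the spectral parameter $-q^{-I-J}$ one of the four coefficients vanishes, and the mean relation reads
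\begin{equation}\label{eq:fused}
\E\big[q^{H(x)}\,\big|\,H(x-J),H(x+I)\big]=\frac{q^{I+J}-q^J}{q^{I+J}-1}\,q^{H(x-J)}+\frac{q^J-1}{q^{I+J}-1}\,q^{H(x+I)}.
\end{equation}
Here $H(x)$ is the height after a block of $I+J$ sites has been brought to equilibrium.

We use two identities that match cases of \eqref{eq:fused}, and we verify both directly. The case $I=J=1$ is one update of ASEP, and it gives G\"artner's linear equation for $q^H$ \cite{Gar88}. The case $J=1$, $I=\infty$ corresponds to the fact that $q^{H(x)}-q^x$ is a martingale in \emph{space} under the equilibrium measure.

The second identity gives access to total variation. Up to a negligible error, the process on the segment is obtained from an ASEP $\xi_t$ on $\Z$ by removing some particles and filling some holes according to equilibrium measures. This reduction follows an idea of \cite{BN22}, where it is expressed through the Hecke algebra. We show that, given $\xi_t$, the resulting density is close to an exponential martingale driven by the increments of $q^{H(x)}-q^x$. We then average over $\xi_t$. A second moment computation shows that only one feature of $\xi_t$ survives the averaging, its height at the origin. That height converges to the KPZ equation.

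\subsection{The KPZ equation in the limit profile of the exclusion process}
Let $k\le N/2$ and $p$ depend on $N$, and set
\[
\rho=\frac{\sqrt k}{\sqrt k+\sqrt n},\qquad \ell=\frac{kn}{(\sqrt k+\sqrt n)^2},\qquad \gamma=1-pq^{-\rho}-(1-p)q^{\rho},\qquad\lambda=\log\frac1\theta .
\]
Our scaling is
\begin{equation}\label{eq:scaling}
\frac kN\to\alpha\in(0,1/2],\qquad \frac{N\theta}{\log^3N}\to\infty,\qquad 2\ell\theta^3\to T\in[0,\infty).
\end{equation}
If $\alpha=1/2$ we also assume that $(\frac12-\frac kN)\log N\to0$. Densities above $1/2$ follow by exchanging particles and holes. Note that $\theta\sim2b$ and $\gamma\sim\frac12\rho(1-\rho)\theta^2$. Define
\[
\epsilon=\begin{cases}\sqrt{2\theta/\lambda}&\text{if }\alpha=1/2,\\ \theta^{1-\rho}&\text{if }\alpha<1/2,\end{cases}
\qquad\qquad t_N=\frac1\gamma\Big(\theta\sqrt{kn}-\log\big(\epsilon\sqrt{4\pi\ell\theta}\big)\Big).
\]

\begin{theorem}\label{thm:main}
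Under this scaling, for every $\tau\in\mathbb R$,
\[
\lim_{N\to\infty}d_N\Big(t_N+\frac\tau\gamma\Big)=\Psi_\alpha\big(e^{-\tau}\W_T\big).
\]
The distance from the packed state has the same limit.
\end{theorem}

\begin{cor}\label{cor:main}
\textup{(i)} The profile tends to $1$ as $\tau\to-\infty$ and to $0$ as $\tau\to\infty$, so cutoff takes place in a window $O(b^{-2})$.

\textup{(ii)} If $b\ll N^{-1/3}$, the profile is $2\Phi(e^{-\tau}/2)-1$ for $\alpha=1/2$. For $\alpha<1/2$ it is the distance between the Poisson processes $Q_{e^{-\tau}}$ and $Q_0$.

\textup{(iii)} For $\tau=-T/24+2^{-1/3}T^{1/3}u$, the profile converges to $1-F_{\mathrm{GUE}}(u)$ as $T\to\infty$.
\end{cor}

\begin{remark}
A Taylor expansion gives $\gamma(\sqrt k+\sqrt n)^2/b=\theta\sqrt{kn}-T/24+o(1)$. Apart from the logarithmic term in $t_N$, the centering in \textup{(iii)} is therefore the mixing time of \cite{LL19,LL20}. The theorem does not cover vanishing biases with $Nb^3\to\infty$ or with $Nb=O(\log^3N)$. It also leaves out the transition between the two families $Q_a$.
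\end{remark}

Section \ref{sec:four} proves the two relations and uses them to represent the law of the process. Section \ref{sec:proof} proves Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Four point relation}\label{sec:four}
Fix $\tau$ and write $t=t_N+\tau/\gamma$. Throughout, $N$ is large. Constants $c,C$ and the symbols $O,o$ may depend on $\alpha,T,\tau$, but never on the initial state.

Let $\LL$ generate the walk on $\Z$ that jumps left at rate $pq^{-\rho}$ and right at rate $(1-p)q^\rho$. With $\kappa=\sqrt{p(1-p)}$, its leftward speed is $\nu=2\kappa\sinh((\frac12-\rho)\theta)$, and $\gamma=4\kappa\sinh(\rho\theta/2)\sinh((1-\rho)\theta/2)$. Hence $\nu\theta\sqrt{kn}/\gamma=n-k+O(N\theta^2)$. With \eqref{eq:scaling} this gives
\begin{equation}\label{eq:time}
t\sim\frac{2(\sqrt k+\sqrt n)^2}\theta,\qquad \nu t=n-k+o(\sqrt t),\qquad \big(\theta^2\rho(1-\rho)\big)^2t\to T,\qquad\frac{\theta^2t}{\lambda^3}\to\infty .
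\end{equation}

We start with the relation for a single update.

\begin{lemma}\label{lem:time}
Let $H_s$ be the height function of an ASEP $\eta$, and let $V_s(x)=q^{H_s(x)-\rho x}$. At every $x$ whose bond rings,
\[
dV_s(x)=(\LL-\gamma)V_s(x)\,ds+V_{s-}(x)\,d\N_s(x).
\]
The $\N(x)$ are orthogonal martingales with jumps $O(\theta)$, and $d\langle\N(x)\rangle_s=c_x\,ds$ with $c_x=\frac{\theta^2}2(\eta_x-\eta_{x+1})^2+O(\theta^3)$.
\end{lemma}
\begin{proof}
After a ring at $x$, the mean of $q^{H(x)}$ is $pq^{H(x-1)}+(1-p)q^{H(x+1)}$. This is clear if $H(x+1)-H(x-1)$ is $0$ or $1$. If the difference is $2$, it follows from $p+(1-p)q^2=q$. This gives the drift. The value $V(x)$ is multiplied by $q^{-1}$ at rate $p\eta_x(1-\eta_{x+1})$, and by $q$ at rate $(1-p)\eta_{x+1}(1-\eta_x)$. This gives the bracket.
\end{proof}

Let $\Omega$ be the set of configurations on $\Z$ for which $H(x)=\sum_{z\le x}\eta_z$ equals $x_+$ when $|x|$ is large. For $\eta\in\Omega$, there are $H(x)-x$ holes to the right of $x$. Let $A(\eta)$ count the pairs consisting of a particle and a hole to its right. The \emph{blocking measure} on $\Omega$ is $\Pi(\eta)\propto q^{-A(\eta)}$. It is reversible for the update at each bond, and $\pi=\Pi(\,\cdot\mid H(-n)=0,\ H(k)=k)$. Define
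\[
\rr_z=q^{z-1-H(z-1)},\qquad m_z=\frac{\eta_z}{\rr_z}-1,\qquad M_x=q^{H(x)}-q^x,\qquad v_z=\frac1{\rr_z}-1=q^{1-z}M_{z-1}.
\]
The next lemma gives the martingale in space, together with its conditional variance.

\begin{lemma}\label{lem:space}
Let $\mathcal F_x=\sigma(\eta_z:z\le x)$. Under $\Pi$,
\[
\E_\Pi[m_z\mid\mathcal F_{z-1}]=0,\qquad \E_\Pi[m_z^2\mid\mathcal F_{z-1}]=v_z,\qquad M_z-M_{z-1}=(q-1)q^{z-1}m_z .
\]
In particular $M$ is a nonnegative martingale, with $\E_\Pi M_x=1$ and $\Var_\Pi M_x=(q-1)q^x$.
\end{lemma}
\begin{proof}
Given $\mathcal F_{z-1}$, the half line $[z,\infty)$ contains $j=H(z-1)-(z-1)$ holes. Their arrangement has weight $q^{-A}$, with $A$ counted inside the half line. Deleting the site $z$ maps the arrangements with $\eta_z=1$ bijectively onto all arrangements, and it lowers $A$ by $j$. Hence $\Pi(\eta_z=1\mid\mathcal F_{z-1})=q^{-j}=\rr_z$, and the three identities follow.

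We have $A\ge H(0)^2$, and $A$ has an exponential tail. So $q^{H(0)}$ has all moments, and $M_x\to1$ in $L^2$ as $x\to-\infty$. The variance of $M_x$ is therefore $\sum_{z\le x}(q-1)^2q^{z-1}=(q-1)q^x$.
\end{proof}

By Markov's inequality, $\Pi(H(-n)>0)\le q^{-n}/(q-1)$ and $\Pi(H(k)>k)\le q^{-k}/(q-1)$. So both $\pi$ and $\Pi_k:=\Pi(\,\cdot\mid H(k)=k)$ are within $o(1)$ of $\Pi$ in total variation. By stationarity and the proof of Lemma \ref{lem:time}, the mean of $q^{H(j)}$ under $\Pi_k$ is a linear combination of $1$ and $q^j$ for $j\le k$. Its values at $-\infty$ and at $k$ give
\begin{equation}\label{eq:Pik}
\E_{\Pi_k}q^{H(j)}=1+(1-q^{-k})q^j,\qquad j\le k .
\end{equation}

The variance formula also shows that the left tail of $\Pi$ is nearly a product measure.

\begin{lemma}\label{lem:product}
Let $\delta\le1$, and let $S$ be a finite set of sites with $q^z\le\delta$. Under $\Pi$, the law of $(\eta_z)_{z\in S}$ is within $\delta$ in total variation of independent Bernoulli variables with means $\varpi_z=q^{z-1}/(1+q^{z-1})$.
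\end{lemma}
\begin{proof}
Put $Y=q^{H(z-1)}\ge1$. Then $\rr_z=q^{z-1}/Y$ and $\varpi_z=q^{z-1}/\E_\Pi Y$, so $\E_\Pi(\rr_z-\varpi_z)^2\le(q-1)q^{3z-3}$. By the chain rule and convexity, the relative entropy is at most
\[
\sum_{z:\,q^z\le\delta}\frac{\E_\Pi(\rr_z-\varpi_z)^2}{\varpi_z(1-\varpi_z)}\le4(q-1)\sum_{z:\,q^z\le\delta}q^{2z-2}\le2\delta^2 .
\]
Pinsker's inequality finishes the proof.
\end{proof}

We now relate the segment to the line. Given an initial state $\eta_0$ on the segment, let $\xi_0$ agree with $\eta_0$ there, with \emph{particles} to the left of the segment and \emph{holes} to the right. Let $\xi_s$ be the ASEP on $\Z$ started from $\xi_0$. Normalize its height function $h_s$ to equal $k$ far to the right. From now on,
\[
V_s(x)=q^{h_s(x)-\rho x}.
\]
Put $x_0=k-n$. Since $h_s(x)\le k+\min\{x-x_0,0\}$ and $k-\rho x_0=\sqrt{kn}$, we have
\begin{equation}\label{eq:wedge}
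V_s(x)\le q^{\sqrt{kn}-\rho(x-x_0)_+-(1-\rho)(x_0-x)_+}.
\end{equation}
Equality holds at $s=0$ for the packed state.

Let $G$ and $G'$ be the height functions of samples from $\Pi_k$ and $\Pi$, independent of each other and of $\xi$. Define configurations $\zeta_s$ and $\hat\eta_s$ through their height functions
\[
H^\zeta_s(x)=G(h_s(x)),\qquad \hat H_s(x)=H_s^\zeta(x)+G'\big(x-H_s^\zeta(x)\big).
\]
In words, the particle of $\xi_s$ at $z$ has the label $h_s(z)$, and $G$ selects the labels that are kept in $\zeta_s$. Then $G'$ selects the holes of $\zeta_s$ that are filled in $\hat\eta_s$. The configuration $\zeta_s$ has $k$ particles, and $\hat\eta_s\in\Omega$.

For a finitely supported $\phi:\Z\to[0,1]$, define
\[
f_\phi=\prod_z(1+\phi_zm_z).
\]
By Lemma \ref{lem:space}, this is a probability density with respect to $\Pi$. For $\{0,1\}$-valued $\phi$ it is a form of the duality function of Sch\"utz \cite{Sch97}.

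\begin{lemma}\label{lem:rep}
For each $s$, $\hat\eta_s$ has the law at time $s$ of the ASEP on $\Z$ started from $\hat\eta_0$. Given $\zeta_s$, it has density $f_{\zeta_s}$ with respect to $\Pi$.
\end{lemma}
\begin{proof}
The first claim is a standard argument with second class particles, as in \cite{FKS91}. Give the kept particles of $\xi_0$ the first class and the others the second class, and run the two-class process. All particles together form the ASEP $\xi$, and the first class particles also form an ASEP. The word of classes, read along the particles of $\xi$, changes only at rings between two adjacent particles. These rings do not affect $\xi$. Given the path of $\xi$, the word therefore evolves as an ASEP in which a time-dependent set of bonds rings. Each such update preserves $\Pi_k$. So at time $s$ the word has law $\Pi_k$ and is independent of $\xi_s$. The same argument applies to the word of filled and unfilled holes of $\zeta$.

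For the second claim, let $\eta\ge\zeta_s$ be obtained from the word $\omega'$. Then $A(\eta)=A(\omega')+\sum_{z:\,\zeta_s(z)=1}(H(z)-z)$. Also $q^{H(z)-z}=1/\rr_z$ when $\eta_z=1$. The density is thus $\prod_{z:\,\zeta_s(z)=1}\eta_z/\rr_z=f_{\zeta_s}$.
\end{proof}

\begin{prop}\label{prop:segment}
We have $\|P_t(\eta_0,\cdot)-\mathrm{Law}(\hat\eta_t)\|_{\TV}\le N^Ce^{-cN\theta}=o(1)$.
\end{prop}
\begin{proof}
Let $H_s$ be the height function on the segment. Since $G(j),G'(j)\ge j_+$, we have $\hat H_0(x)\ge\max\{h_0(x),0,x\}=H_0(x)$. Run the segment process and the ASEP from $\hat\eta_0$ under the basic coupling. Outside $(-n,k)$, $H_s(x)$ stays at the least possible value $x_+$, so the order is preserved. By Lemma \ref{lem:space} and \eqref{eq:Pik},
\[
\E q^{\hat H_t(x)}=\E q^{H^\zeta_t(x)}+q^x\le1+\E q^{h_t(x)}+q^x .
\]
The two processes therefore differ at time $t$ with probability at most
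\begin{equation}\label{eq:differ}
\sum_x\frac{\E q^{\hat H_t(x)}-\E q^{H_t(x)}}{(q-1)q^{x_+}}\le\frac1{q-1}\sum_xe^{-c\theta|x|}\,\mathsf e_t(x),
\end{equation}
where $\mathsf e_s(x)=q^{-\rho x}\big(1+q^x+\E q^{h_s(x)}-\E q^{H_s(x)}\big)$.

By Lemma \ref{lem:time}, $\partial_s\mathsf e=(\LL-\gamma)\mathsf e$ on $(-n,k)$. On this interval, $\mathsf e_0\le q^{\rho n}+q^{(1-\rho)k}\le2e^{-cN\theta}q^{\sqrt{kn}}$. Outside it, \eqref{eq:wedge} and Lemma \ref{lem:time} give $\mathsf e_s\le e^{-cN\theta}+q^{\sqrt{kn}}e^{-\gamma s}$. Also $q^{\sqrt{kn}}e^{-\gamma t}\le N$. The Feynman--Kac formula now gives, for all $x$,
\[
\mathsf e_t(x)\le3Ne^{-cN\theta}+N\,\PP_x\big(\text{the $\LL$-walk visits }(-n,k)^c\text{ by time }t\big).
\]
If $|x|\le k/4$, then by \eqref{eq:time} the mean position of the walk stays at distance at least $k/2$ from both ends. So the last probability is at most $2e^{-cN^2/t}\le 2e^{-c'N\theta}$. If $|x|>k/4$, the weight in \eqref{eq:differ} is at most $e^{-cN\theta}$. Summing over $x$ completes the proof.
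\end{proof}

\section{Proof of the main results}\label{sec:proof}
Normalize $V$ by
\[
U_s=\sqrt{4\pi\ell\theta}\;q^{-\sqrt{kn}}e^{\gamma s}\,V_s,\qquad\text{so that}\qquad V_t=e^{-\tau}\epsilon\,U_t .
\]
Theorem \ref{thm:main} splits into two propositions.

\begin{prop}[reduction to one height]\label{prop:reduction}
Take any sequence of initial states such that $a_N:=e^{-\tau}U_t(0)$ converges in law to a limit $a$. Then $\|P_t(\eta_0,\cdot)-\pi\|_{\TV}\to\Psi_\alpha(a)$.
\end{prop}

\begin{prop}[KPZ limit]\label{prop:kpz}
For the packed state, $U_t(0)$ converges in law to $\W_T$.
\end{prop}

At density $1/2$, Proposition \ref{prop:kpz} is due to \cite{ACQ11}, building on \cite{BG97}. For other densities see \cite{BO17}. We include a proof that applies to every sequence satisfying \eqref{eq:scaling}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The two propositions give the limit for the packed state. For any other sequence of states, the basic coupling bounds $U_t(0)$ by its value for the packed state. Hence every subsequential limit $a$ of $a_N$ can be coupled so that $a\le e^{-\tau}\W_T$. It remains to show that $a\le a'$ implies $\Psi_\alpha(a)\le\Psi_\alpha(a')$.

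For $\alpha=1/2$ this is clear from the formula for $\Psi_{1/2}$. For $\alpha<1/2$, restrict the point processes to a compact interval. The density of $\E Q_a$ with respect to $Q_0$ increases when a point is added. So the distance is attained on an increasing event $E$, and $Q_u(E)$ increases with $u$. As the interval grows to $(0,\infty)$, the restricted distances converge to the unrestricted ones.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (ii) is the case $T=0$. For the other parts, note that $\|Q_u-Q_0\|_{\TV}\to0$ as $u\to0$. In the Poisson case this holds because the squared Hellinger distance is at most a constant times
\[
\int_0^\infty\min\{uy^{\rho_*-1},\,u^2y^{2\rho_*-2}\}\,dy,
\]
and $\rho_*<1/2$. Moreover, there are events $E_K$ with $Q_0(E_K)\to0$ and $\inf_{u\ge K}Q_u(E_K)\to1$ as $K\to\infty$. One can take the event that the Gaussian variable, or the number of points in $(0,1]$, exceeds $K/2$. So if $a_i$ converges in law to a variable with values in $\{0,\infty\}$, then $\Psi_\alpha(a_i)$ converges to the probability of the value $\infty$. Part (i) now follows from $\W_T>0$, and part (iii) from \eqref{eq:TW}.
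\end{proof}

Both propositions rely on the following estimates.

\begin{lemma}\label{lem:moments}
The following hold uniformly in the initial state.

\textup{(i)} $\E U_s(x)^2\le Ct/s$ for $0<s\le t$, and $\Var U_t(x)\le C\theta^2\sqrt t$.

\textup{(ii)} $\E\max_{|z|\le2\lambda/\theta}U_t(z)^2\le C$.

\textup{(iii)} Let $w_z=\xi_t(z)U_t(z)-\rho U_t(0)$. There is a bounded function $\omega$, independent of $N$ and vanishing at infinity, such that $|\E w_yw_z|\le\omega(y-z)+o(1)$ uniformly for $|y|,|z|\le2\lambda/\theta$.
\end{lemma}
\begin{proof}
Let $\p_s(x,y)$ be the transition kernel of $\LL$, and let $\nabla g(x)=g(x)-g(x-1)$ act on the first variable. The Fourier transform of $\p_s$ has modulus $e^{-(1-\gamma)s(1-\cos\vartheta)}$. This gives the usual bounds
\begin{gather*}
\p_s\le Cs^{-1/2},\qquad|\nabla\p_s|\le Cs^{-1},\qquad\sum_y|\nabla\p_s(x,y)|^2\le C(1+s)^{-3/2},\\
\int_0^\infty\sum_y\big(\p_s(z,y)-\p_s(0,y)\big)^2ds\le C|z|.
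\end{gather*}
By Lemma \ref{lem:time},
\begin{equation}\label{eq:mild}
U_s(x)=\p_sU_0(x)+\int_0^s\sum_y\p_{s-s'}(x,y)\,U_{s'-}(y)\,d\N_{s'}(y),
\end{equation}
with $d\langle\N(y)\rangle\le C\theta^2ds$. By \eqref{eq:wedge}, all the sums below are finite and $\sum_xU_0(x)\le C\sqrt t$. Recall also that $\theta^2\sqrt t\le C$.

Let $S(s)=\sum_x\E U_s(x)^2$ and $B(s)=\sup_x\E U_s(x)^2$. From \eqref{eq:mild},
\[
S(s)\le Cts^{-1/2}+C\theta^2\int_0^s(s-s')^{-1/2}S(s')\,ds' .
\]
Iterating gives $S(s)\le Cts^{-1/2}$ for $s\le t$. Next, split the integral in \eqref{eq:mild} at $s/2$ to get
\[
\Var U_s(x)\le C\theta^2s^{-1}\int_0^{s/2}S(s')\,ds'+C\theta^2\int_{s/2}^s(s-s')^{-1/2}B(s')\,ds' .
\]
Thus $sB(s)\le Ct+C\theta^2\int_0^s(s-s')^{-1/2}s'B(s')\,ds'$, and a second iteration gives $sB(s)\le Ct$. This proves (i).

Apply the same splitting to differences of $U_t$. Use $S$ and the bound on $|\nabla\p|$ before time $t/2$, and use $B$ afterwards. This gives
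\begin{equation}\label{eq:diff}
\E\big(U_t(z)-U_t(0)\big)^2\le C\Big(\frac{z^2}t+\theta^2|z|\Big),\qquad\big|\E\,\nabla U_t(y)\nabla U_t(z)\big|\le\frac Ct+\theta^2\omega(y-z),
\end{equation}
where
\[
\omega(d)=C\sup_N\int_0^\infty\sum_y|\nabla\p_s(0,y)\,\nabla\p_s(d,y)|\,ds .
\]
The part $s>s_0$ of this integral is $O(s_0^{-1/2})$ by Cauchy--Schwarz. The part $s\le s_0$ vanishes as $|d|\to\infty$, uniformly in $N$, since the jump rates are bounded. So $\omega$ is bounded and vanishes at infinity.

For $|z|\le2\lambda/\theta$, the first bound in \eqref{eq:diff} is $o(1/\lambda)$ by \eqref{eq:time}. Neighboring values of $U_t$ differ by a factor of at most $q$. So the maximum in (ii) is at most a constant times the maximum over a grid of $O(\lambda)$ points, and (ii) follows.

Finally, $\nabla U_t(z)=U_t(z)(1-q^{\rho-\xi_t(z)})=\theta U_t(z)(\xi_t(z)-\rho+O(\theta))$. Hence
\[
w_z=\theta^{-1}\nabla U_t(z)+\rho\big(U_t(z)-U_t(0)\big)+O(\theta U_t(z)).
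\]
The first term is bounded in $L^2$, and the other two are $o(1)$ in $L^2$. Part (iii) follows from \eqref{eq:diff} and $\theta^2t\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
We omit the time index $t$ from $\xi,\zeta,h,V$. By Lemma \ref{lem:rep}, Proposition \ref{prop:segment} and $\|\pi-\Pi\|_{\TV}=o(1)$, we must show that
\[
\E_\Pi(1-F)_+\to\Psi_\alpha(a),\qquad\text{where }F=\E f_\zeta .
\]
Here $\E$ averages over $\xi$ and $G$. Norms are taken with respect to $\Pi$. Fix large numbers $K$ and $R$, which we send to infinity at the end. The terms $o(1)$ and the constants $C_{K,R}$ may depend on them, but $C$ does not.

Define the window
\[
\mathsf W=\begin{cases}\{z:\ \theta\lambda^{1/2}\le q^z\le\theta^{-1}\lambda^{-1/2}\}&\text{if }\alpha=1/2,\\ \{z:\ \theta/R\le q^z\le\theta^{-1}\lambda^{-1/2}\}&\text{if }\alpha<1/2,\end{cases}
\]
and the weights $g_z=\epsilon^2q^{(2\rho-1)z+1}$. The window lies in $[-2\lambda/\theta,2\lambda/\theta]$. Summing geometric series gives
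\begin{gather}
\epsilon\sum_{z\notin\mathsf W}q^{\rho z-z_+}\le CR^{-\rho}+o(1),\qquad\max_{\mathsf W}\epsilon q^{\rho z}\to0,\qquad\max_{\mathsf W}\epsilon q^{(\rho-1)z}\le C_{K,R},\label{eq:W1}\\
\max_{\mathsf W}g_z\to0,\qquad\sum_{\mathsf W}g_z\le C_{K,R}.\label{eq:W2}
\end{gather}
If $\alpha=1/2$, then $q^{\rho z}\sim q^{z/2}$ on $\mathsf W$. In this case the last maximum in \eqref{eq:W1} tends to $0$, and $\rho^2\sum_{\mathsf W}g_z\to1$.

\medskip\noindent\textbf{Step 1} (particles outside the window). Take differences in \eqref{eq:Pik} to obtain
\begin{equation}\label{eq:zeta}
\E\big[\zeta_zq^{H^\zeta(z-1)}\,\big|\,\xi\big]=\xi_z(1-q^{-k})q^{h(z)-1}\le q^{\rho z}V(z).
\end{equation}
By Lemma \ref{lem:moments}(i), $\E V(z)\le C\epsilon$. So the expected number of particles of $\zeta$ to the left of $\mathsf W$ is at most $C\epsilon\sum_{z<\min\mathsf W}q^{\rho z}$.

On the right we remove the factors of $f_\zeta$ one at a time. We have $\E_\Pi[|m_z|\mid\mathcal F_{z-1}]=2(1-\rr_z)\le2v_z$. Under the density $f_{\zeta\mathbf 1_{(-\infty,z)}}$, the filling construction and Lemma \ref{lem:space} show that $M_{z-1}$ has mean $q^{H^\zeta(z-1)}$. Therefore
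\[
\big\|f_{\zeta\mathbf 1_{(-\infty,z]}}-f_{\zeta\mathbf 1_{(-\infty,z)}}\big\|_1\le2\zeta_z\,q^{1-z}q^{H^\zeta(z-1)} .
\]
Sum over $z>\max\mathsf W$ and use \eqref{eq:zeta} and \eqref{eq:W1}. Together with the bound on the left, this gives
\[
\|F-\E f_{\zeta\mathbf 1_{\mathsf W}}\|_1\le CR^{-\rho}+o(1).
\]

\medskip\noindent\textbf{Step 2} (averaging over $G$). Let $\G=\{\max_{\mathsf W}V\le K\epsilon\}$. By Lemma \ref{lem:moments}(ii), $\PP(\G^c)\le CK^{-2}$. On $\G$, the labels of the particles of $\xi$ in $\mathsf W$ satisfy $q^{h(z)}\le K\epsilon q^{\rho z}=o(1)$. By Lemma \ref{lem:product}, given $\xi$, the law of $\zeta\mathbf 1_{\mathsf W}$ is within $o(1)$ of the product measure with means
\begin{equation}\label{eq:phi}
\phi_z=\xi_z\varpi_{h(z)}=(1+o(1))\,\epsilon q^{\rho z}\big(\rho a_N+e^{-\tau}w_z\big),\qquad z\in\mathsf W.
\end{equation}
Set $\phi_z=0$ outside $\mathsf W$. Since $f_\zeta$ is multilinear in $\zeta$, its mean under this product measure is $f_\phi$. Hence
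\[
\big\|F-\E[f_\phi;\G]\big\|_1\le C(K^{-2}+R^{-\rho})+o(1).
\]

\medskip\noindent\textbf{Step 3} (second moments). Let $\mathcal R$ be the set of sequences supported on $\mathsf W$ with $0\le\phi_z\le K\epsilon q^{\rho z}$. For $\phi,\phi'\in\mathcal R$ put
\[
\langle\phi,\phi'\rangle=\sum_zq^{1-z}\phi_z\phi'_z\le C_{K,R}.
\]
Let $z_*$ be the first $x\ge\min\mathsf W-1$ with $|M_x-1|>\lambda^{-1/8}$, and let $\mathcal B=\{z_*\le\max\mathsf W\}$. By Lemma \ref{lem:space} and Kolmogorov's inequality, $\Pi(\mathcal B)\le C\lambda^{-1/4}$. Define $\tilde f_\phi=\prod_{z\le z_*}(1+\phi_zm_z)$. We claim that, uniformly on $\mathcal R$,
\begin{equation}\label{eq:second}
\|f_\phi-\tilde f_\phi\|_1=o(1),\qquad\E_\Pi\big[\tilde f_\phi\tilde f_{\phi'}\big]=e^{\langle\phi,\phi'\rangle}+o(1).
\end{equation}

For $z\in\mathsf W$ with $z\le z_*$ we have $v_z=(1+o(1))q^{1-z}$. Since $m_z\in\{-1,v_z\}$, \eqref{eq:W1} gives $|\phi_zm_z|\le C_{K,R}$. So the conditional fourth moment of $1+\phi_zm_z$ is at most $1+C_{K,R}\phi_z^2q^{1-z}$, and $\|\tilde f_\phi\|_4\le C_{K,R}$. By optional stopping, $\|f_\phi-\tilde f_\phi\|_1\le2\E_\Pi[\tilde f_\phi;\mathcal B]=o(1)$.

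Next let $\Gamma=\prod_{z\le z_*}(1+\phi_z\phi'_zv_z)$. By Lemma \ref{lem:space}, $\tilde f_\phi\tilde f_{\phi'}/\Gamma$ has mean one, and it is bounded in $L^2$. The variable $\Gamma$ is bounded, and by \eqref{eq:W2} it equals $e^{\langle\phi,\phi'\rangle}+o(1)$ outside $\mathcal B$. This proves \eqref{eq:second}.

\medskip\noindent\textbf{Step 4} (averaging over the local structure of $\xi$). Let $\beta_z=\rho\epsilon q^{\rho z}\mathbf 1_{\mathsf W}(z)$. On $\G$, both $a_N\beta$ and the sequence $\phi$ from \eqref{eq:phi} lie in $\mathcal R$. Mark the quantities of an independent copy of $\xi$ by a prime. By Lemma \ref{lem:moments}(iii) and \eqref{eq:W2},
\[
\E\Big(\sum_{\mathsf W}g_zw_z\Big)^2=\sum_{y,z\in\mathsf W}g_yg_z\,\E w_yw_z\to0,\qquad\E\Big(\sum_{\mathsf W}g_zw_zw'_z\Big)^2=\sum_{y,z\in\mathsf W}g_yg_z\,(\E w_yw_z)^2\to0 .
\]
By \eqref{eq:phi}, on $\G\cap\G'$ each of $\langle\phi,\phi'\rangle$, $\langle\phi,a_N'\beta\rangle$ and $\langle a_N\beta,\phi'\rangle$ therefore differs from $a_Na_N'\langle\beta,\beta\rangle$ by a quantity that tends to $0$ in probability. By \eqref{eq:second} and bounded convergence,
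\[
\big\|\E[\tilde f_\phi-\tilde f_{a_N\beta};\G]\big\|_2^2=\E\Big[e^{\langle\phi,\phi'\rangle}-2e^{\langle\phi,a_N'\beta\rangle}+e^{a_Na_N'\langle\beta,\beta\rangle};\,\G\cap\G'\Big]+o(1)\to0 .
\]
We have shown that
\begin{equation}\label{eq:F}
\big\|F-\E[\tilde f_{a_N\beta};\G]\big\|_1\le C(K^{-2}+R^{-\rho})+o(1).
\end{equation}

\medskip\noindent\textbf{Step 5} (the limit of $\tilde f_{u\beta}$ under $\Pi$). First let $\alpha=1/2$. The martingale $X=\sum_{z\le z_*}\beta_zm_z$ has increments that are uniformly $o(1)$. The sum of their conditional variances is bounded, and it tends to $\lim\rho^2\sum_{\mathsf W}g_z=1$ in probability. By the martingale central limit theorem \cite[Chapter 3]{HH80}, $X$ converges in law to a standard normal variable. The sum of the squared increments also tends to $1$ in probability. Expanding the logarithm gives $\log\tilde f_{u\beta}=uX-u^2/2+o(1)$ in probability, uniformly for $u\in[0,K]$. So $(\tilde f_{u\beta})_{u\le K}$ converges in law, in $C[0,K]$, to $(dQ_u/dQ_0)_{u\le K}$ under $Q_0$.

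Now let $\alpha<1/2$, and use the coordinate $y=q^z/\theta$. Let $\beta^\circ$ be the restriction of $\beta$ to $y\le R'$. By \eqref{eq:second},
\[
\sup_{u\le K}\|\tilde f_{u\beta}-\tilde f_{u\beta^\circ}\|_2^2\le C_{K,R}\int_{R'}^\infty y^{2\rho_*-2}dy+o(1),
\]
and the integral vanishes as $R'\to\infty$. By Lemma \ref{lem:product}, the particles with $y\in[1/R,R']$ converge to a unit rate Poisson process $\mathcal P$ on this interval. Here $\beta_z=\rho\theta y^\rho$, and consecutive values of $y$ differ by $(1+o(1))\theta y$. Outside $\mathcal B$, a particle contributes the factor $1+u\beta_zv_z=1+u\rho_*y^{\rho_*-1}+o(1)$, and a hole contributes $1-u\beta_z$. Hence $(\tilde f_{u\beta^\circ})_{u\le K}$ converges in law, in $C[0,K]$, to
\[
\exp\Big(-u\int_{1/R}^{R'}\rho_*y^{\rho_*-1}dy\Big)\prod_{y\in\mathcal P}\big(1+u\rho_*y^{\rho_*-1}\big).
\]
This is $dQ_u/dQ_0$ for the processes restricted to $[1/R,R']$.

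To conclude, pass to a subsequence along which the measures $\PP(\{a_N\in\cdot\}\cap\G)$ on $[0,K]$ converge. The limit is dominated by the law of $a$ and has mass at least $1-CK^{-2}$. The map $x\mapsto(1-x)_+$ is bounded and $1$-Lipschitz on $[0,\infty)$, so we can combine \eqref{eq:F} with the convergence just proved. If $\alpha=1/2$, every limit point of $\E_\Pi(1-F)_+$ is within $C(K^{-2}+R^{-\rho_*})$ of $\Psi_{1/2}(a)$, where $\rho_*=1/2$. If $\alpha<1/2$, we also let $R'\to\infty$, and the same holds with the distance between $\E Q_a$ and $Q_0$ restricted to $[1/R,\infty)$. Letting $K,R\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kpz}]
For the packed state, \eqref{eq:wedge} and \eqref{eq:time} show that $U_0$ has total mass $(1+o(1))\sqrt{2\pi t}$. This mass is concentrated within distance $O(1/\theta)=o(\sqrt t)$ of $x_0$. Since $\nu t=-x_0+o(\sqrt t)$, the local central limit theorem gives $\E U_t(0)\to1$. If $T=0$, the variance bound in Lemma \ref{lem:moments}(i) completes the proof.

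Assume $T>0$. Put $c_*=\theta^2\rho(1-\rho)$, and use the rescaled coordinates $(s/t,\,(x-x_0-\nu s)/\sqrt t)$.

\medskip\noindent\textbf{Step 1} (the bracket averages to $c_*$). Fix $\delta>0$ and a smooth $\chi:[0,\infty)\to[0,1]$ that vanishes on $[0,\delta]$ and equals $1$ on $[2\delta,\infty)$. Let $J_1,J_2$ vanish on $[0,\delta]$ and solve $uJ_1'(u)=\chi(u)$ and $u^2J_2''(u)=\chi(u)$. Both have bounded derivatives. Constants in this step may depend on $\delta$.

By Lemma \ref{lem:time} and Taylor's formula, the drift of $J_2(U(x))$ is $J_2'(U)\LL U+\frac12\chi(U)c_x+O(\theta^3)$. Since $U(x-1)/U(x)=q^{\rho-\xi_x}$ and $U(x+1)/U(x)=q^{\xi_{x+1}-\rho}$, we also have
\begin{gather*}
\LL[J_2(U)]=J_2'(U)\LL U+\tfrac{\theta^2}4\chi(U)\big[(\xi_x-\rho)^2+(\xi_{x+1}-\rho)^2\big]+O(\theta^3),\\
J_1(U(x+1))-J_1(U(x-1))=\theta\chi(U)(\xi_x+\xi_{x+1}-2\rho)+O(\theta^2).
\end{gather*}
Use $(\xi_x-\rho)^2=\rho(1-\rho)+(1-2\rho)(\xi_x-\rho)$ to write the drift as
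\[
\tfrac12\chi(U)(c_x-c_*)+\LL[J_2(U)]-\tfrac\theta4(1-2\rho)\big[J_1(U(x+1))-J_1(U(x-1))\big]+O(\theta^3).
\]

Let $\Theta$ be a smooth function of the rescaled coordinates with compact support in $(0,1)\times\mathbb R$. Integrate $\sum_x\Theta\,dJ_2(U(x))$ in time, and move all derivatives and differences onto $\Theta$. This produces factors $O(1/t+\theta/\sqrt t)=o(\theta^2)$. By Lemma \ref{lem:moments}(i), $J_1(U)$ and $J_2(U)$ have bounded means on the support of $\Theta$, and the martingale part has variance $O(\theta^2t^{3/2})$. Therefore
\begin{equation}\label{eq:bracket}
\frac1{c_*t^{3/2}}\int_0^t\sum_x\Theta\,\chi(U_s(x))\,(c_x-c_*)\,ds\to0\quad\text{in }L^1 .
\end{equation}
Since $c_x=O(c_*)$, this remains true when $\Theta$ is the indicator of a rectangle.

\medskip\noindent\textbf{Step 2} (changing the noise where $U$ is small). Let $\mathsf B(x)$ be independent Brownian motions, independent of $\xi$, and define
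\[
d\N'(x)=\sqrt{\chi(U_{s-}(x))}\,d\N(x)+\sqrt{c_*\big(1-\chi(U_{s-}(x))\big)}\,d\mathsf B(x).
\]
These martingales are orthogonal, with brackets $(c_*+\chi(U)(c_x-c_*))\,ds\le C\theta^2ds$. By \eqref{eq:bracket} and the martingale central limit theorem \cite[Theorem 7.1.4]{EK86}, the integrals of $c_*^{-1/2}t^{-3/4}d\N'$ over finitely many rescaled rectangles converge jointly to the integrals of white noise.

Let $U'$ solve \eqref{eq:mild} with $\N'$ in place of $\N$ and with the same initial data. The bracket of $U(d\N-d\N')$ is at most $C\theta^2\delta^2ds$. So $E(s)=\sup_x\E(U_s(x)-U'_s(x))^2$ satisfies
\[
E(s)\le C\theta^2\int_0^s(s-s')^{-1/2}\big(\delta^2+E(s')\big)\,ds' .
\]
This gives $E(t)\le C\delta^2$, with $C$ independent of $\delta$. It now suffices to show that $U'_t(0)$ converges in law to $\W_T$ for each $\delta$.

\medskip\noindent\textbf{Step 3} (chaos expansion). We argue as in \cite{AKQ14}. Iterating \eqref{eq:mild} gives $U'_t(0)=\E U_t(0)+\sum_{j\ge1}I_j$, where $I_j$ is the $j$-fold time-ordered integral against $\N'$ of the kernel
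\[
\mathsf k_j=\p_{s_1}U_0(x_1)\prod_{i=1}^j\p_{s_{i+1}-s_i}(x_{i+1},x_i),\qquad(s_{j+1},x_{j+1})=(t,0).
\]
Fix the rescaled times. In the rescaled space coordinates, $t^{j/2}\mathsf k_j$ has total mass $\E U_t(0)\to1$, and it converges pointwise to $\psi_j$ by the local central limit theorem. By Scheff\'e's lemma it converges in $L^1$. With $s_0=0$, it is bounded by
\[
C^{j+1}\prod_{i=0}^j\big((s_{i+1}-s_i)/t\big)^{-1/2},
\]
which is integrable over the rescaled time simplex. Hence $t^{j/2}\mathsf k_j\to\psi_j$ in $L^2$ of space and time, and $\E I_j^2\le C^{j}/\Gamma(\frac{j+1}2)$.

The bound on the brackets of $\N'$ lets us approximate each $I_j$ in $L^2$, uniformly in large $N$, by replacing its kernel with a step function. We take the step function to be a linear combination of products of rectangles with disjoint, ordered time intervals. The resulting integral is a polynomial in the rectangle integrals of Step 2. Since $c_*^{1/2}t^{1/4}\to T^{1/4}$ by \eqref{eq:time}, the $I_j$ converge jointly in law to the terms of \eqref{eq:chaos}. Their second moments are uniformly summable, so $U'_t(0)$ converges in law to $\W_T$.
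\end{proof}

\begin{thebibliography}{BBHM05}
\bibitem[AKQ14]{AKQ14} T. Alberts, K. Khanin, J. Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42 (2014).
\bibitem[ACQ11]{ACQ11} G. Amir, I. Corwin, J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem[BBHM05]{BBHM05} I. Benjamini, N. Berger, C. Hoffman, E. Mossel. Mixing times of the biased card shuffling and the asymmetric exclusion process. \emph{Trans. Amer. Math. Soc.} 357 (2005).
\bibitem[BG97]{BG97} L. Bertini, G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183 (1997).
\bibitem[BG19]{BG19} A. Borodin, V. Gorin. A stochastic telegraph equation from the six-vertex model. \emph{Ann. Probab.} 47 (2019).
\bibitem[BO17]{BO17} A. Borodin, G. Olshanski. The ASEP and determinantal point processes. \emph{Comm. Math. Phys.} 353 (2017).
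\bibitem[BN22]{BN22} A. Bufetov, P. Nejjar. Cutoff profile of ASEP on a segment. \emph{Probab. Theory Related Fields} 183 (2022).
\bibitem[EK86]{EK86} S. Ethier, T. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.
\bibitem[FKS91]{FKS91} P. A. Ferrari, C. Kipnis, E. Saada. Microscopic structure of travelling waves in the asymmetric simple exclusion process. \emph{Ann. Probab.} 19 (1991).
\bibitem[G\"ar88]{Gar88} J. G\"artner. Convergence towards Burgers' equation and propagation of chaos for weakly asymmetric exclusion processes. \emph{Stochastic Process. Appl.} 27 (1988).
\bibitem[HH80]{HH80} P. Hall, C. Heyde. \emph{Martingale Limit Theory and Its Application}. Academic Press, 1980.
\bibitem[HS23]{HS23} J. He, D. Schmid. Limit profile for the ASEP with one open boundary. arXiv:2307.14941.
\bibitem[LL19]{LL19} C. Labb\'e, H. Lacoin. Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling. \emph{Ann. Probab.} 47 (2019).
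\bibitem[LL20]{LL20} C. Labb\'e, H. Lacoin. Mixing time and cutoff for the weakly asymmetric simple exclusion process. \emph{Ann. Appl. Probab.} 30 (2020).
\bibitem[Lac16a]{Lac16a} H. Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. \emph{Ann. Probab.} 44 (2016).
\bibitem[Lac16b]{Lac16b} H. Lacoin. The cutoff profile for the simple exclusion process on the circle. \emph{Ann. Probab.} 44 (2016).
\bibitem[LP16]{LP16} D. Levin, Y. Peres. Mixing of the exclusion process with small bias. \emph{J. Stat. Phys.} 165 (2016).
\bibitem[Lin20]{Lin20} Y. Lin. The stochastic telegraph equation limit of the stochastic higher spin six vertex model. arXiv:2005.00620.
\bibitem[Mue91]{Mue91} C. Mueller. On the support of solutions to the heat equation with noise. \emph{Stochastics Stochastics Rep.} 37 (1991).
\bibitem[Sch97]{Sch97} G. Sch\"utz. Duality relations for asymmetric exclusion processes. \emph{J. Stat. Phys.} 86 (1997).
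\bibitem[Zha22]{Zha22} L. Zhang. Cutoff profile of the Metropolis biased card shuffling. arXiv:2208.13383.
\end{thebibliography}
\end{document}
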